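\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\sumj}{\sideset{}{'}\sum_j}

\title{Smoothed Particle Hydrodynamics for the Compressible Euler Equations:
Stability and the Sharp Condition for Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the classical smoothed particle hydrodynamics (SPH) method converges
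to smooth periodic solutions of the compressible Euler equations. The result holds
in every dimension and for a general class of equations of state that includes all
ideal gases. It covers the Gaussian kernel and a family of compactly supported
kernels, allows disordered particles, and needs no remeshing or artificial viscosity.
For $N$ particles and smoothing length $\ep\to0$, the only coupling required is that
the number of neighbors $N\ep^d$ tend to infinity, however slowly. This condition
is also necessary: without it, a saturation error persists for every arrangement of
the particles. The proof treats SPH as a kernel collocation scheme with moving centers
and compares its nodal quadratic form with the continuous form defined by the Fourier
symbol of the kernel. The comparison shows that the particle volumes never add up to
more than the volume of the domain, and that the missing volume controls the disorder
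of the particles.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Om=\R^d/\Z^d$ be the torus of dimension $d\ge1$. A gas with density $\rho$,
velocity $u$ and specific entropy $s$ obeys, as long as the flow is smooth, the
Euler equations
\begin{equation}\label{euler}
D_t\tau=\tau\dv u,\qquad D_tu=-\tau\nabla p,\qquad D_ts=0
\qquad\text{in }[0,T]\times\Om .
\end{equation}
Here $\tau=1/\rho$ and $D_t=\partial_t+u\cdot\nabla$. The pressure
$p=-\partial_\tau e$ and the temperature $\theta=\partial_se$ are determined by the
specific internal energy $e(\tau,s)$. Smoothed particle hydrodynamics, due to Lucy
\cite{Lucy} and to Gingold and Monaghan \cite{GM}, replaces the gas by $N$ moving
particles. The density is represented by translates of a radial kernel of width $\ep$,
and the equation of state is imposed at their centers. The method is a standard tool
in astrophysics and engineering \cite{Monaghan}.

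Truncation error studies and computations indicate that SPH should converge when
\begin{equation}\label{limit}
\ep\to0\qquad\text{and}\qquad N\ep^d\to\infty ;
\end{equation}
see \cite{Quinlan,Rasio,Zhu}. A proof has to deal with particles that become
disordered as they move, and convergence heads the list of open challenges for the
method in \cite{Vacondio}. Linear analysis relates two instabilities to negative
pressure \cite{Swegle} and to negative values of the Fourier transform of the kernel
\cite{DA}. Rigorous nonlinear results are of several kinds. In \cite{DGP,Evers} the
limit $N\to\infty$ is taken at fixed $\ep$, which leads to a regularized system.
Upwind variants of SPH for scalar conservation laws are analyzed in \cite{BMV}.
General barotropic fluids are treated in \cite{GMN} for a different particle method,
in which the pressure is computed by optimal transport. The closest results are those
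of Oelschl\"ager \cite{Oel} and of Franz and Wendland \cite{FW1,FW2}, who take a joint
limit with $\ep$ tied to a power of the particle spacing. They concern the single
pressure law $p=\rho^2/2$, for which SPH reduces to a system with a pair potential and
its potential energy is a quadratic form. Other pressure laws, including those of
monatomic and diatomic gases, produce many-body forces. We know of no earlier proof
that the classical scheme converges for such gases under \eqref{limit}.

In this paper we give such a proof and show that the condition $N\ep^d\to\infty$ cannot
be weakened. Our starting point is the work of Tian, Wu and Zhang \cite{TWZ} on Gaussian
collocation for the fractional Poisson equation. They couple the kernel width to the
grid size and split the error into a convergent part and a saturation part in the sense
of \cite{MS}. They obtain stability by comparing the collocation form with a continuous
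Galerkin form, using the positivity of the Fourier symbol and a splitting of Gaussian
mixtures into low and high frequencies. We follow this plan for SPH. Their comparison
uses the Toeplitz structure of a fixed grid, which moving particles do not have. What
replaces it is the observation that the SPH densities form a positive eigenvector, with
eigenvalue one, of the volume-weighted collocation matrix. Schur's test then gives a
comparison that is valid for every particle configuration (Proposition~\ref{prop:vol}).

Several other ideas are borrowed. We insert the comparison into the relative energy
method of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna}, which was applied to
particle systems in \cite{GMN,Oel,Serfaty}. Our hypothesis on compactly supported
kernels is of the type used in \cite{FW1,Oel}. The Gaussian does not satisfy it, and
the resulting logarithmic loss is handled as in Yudovich's uniqueness proof
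\cite{Yud}. The bound on the total particle volume is a relative of the inequality
between the spread and the magnitude of a positive definite metric space
\cite{Willerton}.

Section~\ref{sec:method} describes the scheme and our assumptions.
Section~\ref{sec:analysis} contains the truncation error and stability estimates and
the main result, Theorem~\ref{thm:conv}. Examples follow in
Section~\ref{sec:examples}, an extension to artificial viscosity in
Section~\ref{sec:visc}, and closing remarks in Section~\ref{sec:concl}. The necessity
of $N\ep^d\to\infty$ is proved in Appendix~\ref{app}.

\section{The SPH method}\label{sec:method}

We identify functions and measures on $\Om$ with periodic ones on $\R^d$. For a kernel
$Y$ on $\R^d$ we write $Y_\ep(x)=\ep^{-d}Y(x/\ep)$ and
$\widehat Y(\xi)=\int Y(x)\exp(-ix\cdot\xi)\,dx$. Throughout, $0<\ep\le1$.
The SPH kernel $W$ is of one of two types.
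\begin{itemize}
\item[(K1)] $W(x)=\pi^{-d/2}\exp(-|x|^2)$, so that $\widehat W(\xi)=\exp(-|\xi|^2/4)$.
\item[(K2)] $W\in C^2_c(\R^d)$ is even and nonnegative, $\int W=1$, $\widehat W>0$, and
$|\xi|\,|\nabla\widehat W(\xi)|\le C\widehat W(\xi)$.
\end{itemize}
In case (K1), $W_\ep$ is a Gaussian radial basis function with shape parameter $1/\ep$.
In both cases $W(0)>0$, $0<\widehat W\le1$, and
\begin{equation}\label{major}
(1+|x|)^3\big(|W|+|\nabla W|+|\nabla^2W|\big)(x)\le CM(x),\qquad M(x):=\exp(-|x|).
\end{equation}
Since $W$ is even, we also have
\begin{equation}\label{smooth}
\|W_\ep*\psi-\psi\|_\infty\le C\ep^2\|\psi\|_{C^2}.
\end{equation}

The internal energy $e$ is a smooth function on $(0,\infty)\times\R$. We put $P=\tau p$
and $e^+=\max\{e,0\}$, and assume the following.
\begin{itemize}
\item[(E1)] The Hessian of $e$ is positive definite, and $p>0$.
\item[(E2)] For each compact interval $S$ there is $C_S$ such that
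$P(\tau,s)\le C_S(1+e^+(\tau,s'))$ for all $\tau>0$ and $s,s'\in S$.
\end{itemize}
Ideal, isentropic and isothermal gases satisfy these conditions; see
Section~\ref{sec:examples}.

Particle $i\in\{1,\dots,N\}$ has position $x_i(t)$, velocity $v_i(t)$, constant mass
$m_i>0$ and constant entropy $s_i$. A primed sum runs over all particles and their
periodic images, and $x_{ij}=x_i-x_j$. The classical SPH scheme \cite{Monaghan} is
\begin{equation}\label{sph}
\begin{gathered}
\rho_i=\sumj m_jW_\ep(x_{ij}),\qquad \dot x_i=v_i,\\
\dot v_i=g_i:=-\sumj m_j\Big(\frac{p_i}{\rho_i^2}+\frac{p_j}{\rho_j^2}\Big)
\nabla W_\ep(x_{ij}).
\end{gathered}
\end{equation}
Here $\tau_i=1/\rho_i$, and $e_i,p_i,P_i$ are the values of $e,p,P$ at
$z_i=(\tau_i,s_i)$. Because $\rho_i\ge m_iW_\ep(0)$, the accelerations are periodic
$C^1$ functions of the positions, and \eqref{sph} has a unique global solution.
Exchanging $i$ and $j$ shows that for any vectors $y_i$, repeated on the periodic images,
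\begin{equation}\label{virtual}
\sum_im_i\,g_i\cdot y_i=-\sum_i\sumj m_im_j\frac{p_i}{\rho_i^2}\,
(y_i-y_j)\cdot\nabla W_\ep(x_{ij}).
\end{equation}
The choice $y_i=v_i$ and the relation $\dot e_i=p_i\dot\rho_i/\rho_i^2$ give
conservation of energy:
\begin{equation}\label{energy}
\sum_im_i(g_i\cdot v_i+\dot e_i)=0 .
\end{equation}

The volume of particle $i$ is $V_i=m_i/\rho_i$. We shall use the measures
\[
\mu=\sum_im_i\delta_{x_i},\qquad \omega=\sum_iV_i\delta_{x_i},\qquad \nu=\omega-dx,
\]
and the numerical density and momentum fields $\rho_N=W_\ep*\mu$ and
$J_N=W_\ep*\sum_im_iv_i\delta_{x_i}$.

\section{Convergence analysis}\label{sec:analysis}

Fix a solution $(\rho,u,s)\in C^3([0,T]\times\Om)$ of \eqref{euler} with $\rho>0$,
and a compact interval $S$ that contains the range of $s$ and all the $s_i$. Symbols
without a particle index, such as $z=(\tau,s)$, $p$ and $P$, refer to this solution.
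Inside a sum over $i$ they are evaluated at $(t,x_i(t))$. Constants $c,C>0$ may depend
on $d$, $W$, $e$, $S$, $T$ and the solution. They do not depend on $N$, $\ep$, the
masses or the positions.

With $w_i=v_i-u(t,x_i)$, the error to be estimated is
\[
\Err(t)=\Big(\sum_im_i|w_i|^2\Big)^{1/2}+\sum_iV_i|\rho_i-\rho|
+\|\rho_N-\rho\|_{L^1(\Om)}+\|J_N-\rho u\|_{L^1(\Om)}.
\]
For a function $f$ of the state, let $f(z_i|z)=f(z_i)-f(z)-Df(z)(z_i-z)$. We define the
\emph{volume defect} by
\[
\cD(\phi)=\int_\Om\phi\,dx-\sum_iV_i\phi(x_i),\qquad \cD=\cD(1)=1-\sum_iV_i,
\]
and the relative energy by
\begin{equation}\label{relE}
\begin{aligned}
\cE&=\sum_im_i\Big(\tfrac12|w_i|^2+e(z_i|z)\Big)+\cD(p)\\
&=\sum_im_i\Big(\tfrac12|w_i|^2+e_i-e-p\tau-\theta(s_i-s)\Big)+\int_\Om p\,dx .
\end{aligned}
\end{equation}
Section~\ref{sec:trunc} bounds $\cE(0)$. Section~\ref{sec:stab} shows that $\cE$ is
coercive and controls its growth. The two estimates are combined in
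Section~\ref{sec:conv}.

\subsection{Truncation error analysis}\label{sec:trunc}

All fields in this subsection are taken at $t=0$. We set $v_i=u(x_i)$ and $s_i=s(x_i)$
and consider three ways of placing the particles. Each comes with a saturation
parameter $\sigma$, which depends only on the number of particles per smoothing length.
\begin{itemize}
\item[(I1)] \emph{Scattered particles.} The torus is partitioned into sets $Q_i$ of
positive measure, $Q_i$ lies within distance $h\le\ep$ of $x_i$, and
$m_i=\int_{Q_i}\rho\,dx$. Put $\sigma=(h/\ep)^2$.
\item[(I2)] \emph{Uniform grid.} The $x_i$ are the points of $h\Z^d/\Z^d$, where $1/h$
is an integer and $h\le\ep$, and $m_i=h^d\rho(x_i)$. Put
$\sigma=\sum_{n\in\Z^d\setminus\{0\}}\widehat W(2\pi n\ep/h)$.
\item[(I3)] \emph{Random particles.} The $x_i$ are independent with density
$\rho/\int_\Om\rho$, the masses are $m_i=N^{-1}\int_\Om\rho$, and $N\ep^d\ge1$.
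Put $\sigma=(N\ep^d)^{-1}$.
\end{itemize}
In case (I2), Poisson summation gives $1+\sigma=h^d\sum_nW_\ep(hn)\le C$.
Thus $\sigma$ and the total mass are bounded in all three cases.

\begin{theorem}[consistency error]\label{thm:cons}
In cases {\rm(I1)} and {\rm(I2)} we have $\cE(0)\le C(\ep^2+\sigma)$. In case
{\rm(I3)} the same bound holds for the expectation of $\cE(0)$.
\end{theorem}

\begin{proof}
For $s\in S$, the function $r\mapsto e(1/r,s)$ is increasing, and by (E2) its derivative
$P/r$ is at most $C(1+e^+)/r$. Hence $e(1/r,s)\le C(1+r)^q$ for some even integer
$q\ge2$. Let $b=\rho_N-\rho$, $\phi=p/\rho^2$ and $\lambda=\mu-\rho\,dx$. We estimate
$e_i-e$ by Taylor's formula if $|b(x_i)|\le\frac12\min\rho$, and by the growth bound
otherwise. The second line of \eqref{relE} gives
\begin{equation}\label{init}
\cE(0)\le-\int_\Om P\,d\lambda+\int_\Om\phi b\,d\mu+C\int_\Om(b^2+b^q)\,d\mu .
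\end{equation}

In case (I1), $\mu$ is obtained from $\rho\,dx$ by moving each point a distance at
most $h$. Therefore $|\int_\Om f\,d\lambda|\le Ch\|\nabla f\|_\infty$ for $f\in C^1(\Om)$.
By \eqref{major} and $h\le\ep$, the function $G=W_\ep*\lambda$ satisfies
$|G|\le Ch/\ep$ and $|\nabla G|\le Ch/\ep^2$. Moreover $b=G+O(\ep^2)$ by
\eqref{smooth}, and
\[
\int_\Om\phi G\,d\mu=\int_\Om\phi G\,d\lambda+\int_\Om W_\ep*(\phi\rho)\,d\lambda
=O(h^2/\ep^2)+O(h).
\]
Since $2h\le\ep^2+h^2/\ep^2$, the claim follows from \eqref{init}.

In case (I2), expand $\rho$ about $x_i$ in
$\rho_i=h^d\sum_n\rho(x_i+hn)W_\ep(hn)$. The linear term cancels by symmetry, so
$b(x_i)=\sigma\rho(x_i)+O(\ep^2)$. The first term of \eqref{init} is the error of the
midpoint rule for $\int_\Om p\,dx$, which is $O(h^2)$. This proves the claim.

In case (I3), the first term of \eqref{init} has mean zero. Condition on $x_i$.
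Particle $i$ and its images contribute $O(\sigma)$ to $\rho_i$. The other particles
contribute $N-1$ independent terms, each with values in $[0,C\sigma]$ and with mean
$N^{-1}(W_\ep*\rho)(x_i)$. Thus $b(x_i)$ has conditional mean $O(\ep^2+\sigma)$. The
centered terms $X_j$ satisfy $\sum_j\mathbb EX_j^2+\sum_j\mathbb EX_j^q\le C\sigma$.
Rosenthal's inequality \cite{Rosenthal} states that
\[
\mathbb E\Big(\sum_jX_j\Big)^q\le
C_q\Big[\Big(\sum_j\mathbb EX_j^2\Big)^{q/2}+\sum_j\mathbb EX_j^q\Big].
\]
Hence the conditional mean of $b(x_i)^2+b(x_i)^q$ is also $O(\ep^2+\sigma)$.
Taking expectations in \eqref{init} completes the proof.
\end{proof}

\subsection{Stability analysis}\label{sec:stab}

In this subsection the masses and positions are arbitrary. For a kernel $Y$ and real
measures $\lambda,\lambda'$ on $\Om$, we write
\begin{equation}\label{form}
\langle\lambda,\lambda'\rangle_Y=\int_\Om(Y_\ep*\lambda')\,d\lambda
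=\sum_{n\in\Z^d}\widehat Y(2\pi\ep n)\,\widehat{\lambda'}(n)\,
\overline{\widehat\lambda(n)},
\end{equation}
where $\widehat\lambda(n)=\int_\Om\exp(-2\pi in\cdot x)\,d\lambda$. If
$\widehat Y\ge0$, we put $\|\lambda\|_Y^2=\langle\lambda,\lambda\rangle_Y$.
A continuous periodic function with nonnegative Fourier coefficients has an absolutely
convergent Fourier series. This justifies \eqref{form} for continuous, rapidly decaying
kernels whose symbol is nonnegative, or is dominated by the symbol of such a kernel.

The basis of the stability proof is the following property of the volume defect.

\begin{proposition}[volume inequality]\label{prop:vol}
Every particle configuration satisfies
\begin{equation}\label{vol1}
0\le\|\nu\|_W^2\le\cD .
\end{equation}
In particular $\sum_iV_i\le1$. For $\psi\in C^2(\Om)$ we have
\begin{gather}
\|\psi\nu\|_W^2\le\cD(\psi^2)+C\ep^2\|\psi\|_{C^2}^2,\label{vol2}\\
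|\cD(\psi)|\le C\|\psi\|_{C^2}(\cD+\ep^2),\qquad
\|\psi\nu\|_W^2\le C\|\psi\|_{C^2}^2(\cD+\ep^2).\label{vol3}
\end{gather}
\end{proposition}

Thus a single number controls the error of the quadrature rule $\omega$ at all
frequencies that the kernel resolves. We deduce this from a comparison between the
form \eqref{form} and the nodal form.

\begin{lemma}[comparison of forms]\label{lem:comp}
For every real function $f$ on the set of particles,
\begin{equation}\label{schur}
\|f\omega\|_W^2\le\sum_iV_if_i^2 .
\end{equation}
Furthermore, $M_\ep*\omega\le C$ on $\Om$.
\end{lemma}

\begin{proof}
The definition of $\rho_i$ can be written as $\sum'_jW_\ep(x_{ij})V_j\rho_j=\rho_i$.
We use $2f_if_j\le f_i^2\rho_j/\rho_i+f_j^2\rho_i/\rho_j$ and the fact that $W$ is even
and nonnegative to get
\[
\sum_i\sumj V_iV_jW_\ep(x_{ij})f_if_j
\le\sum_i\frac{V_if_i^2}{\rho_i}\sumj W_\ep(x_{ij})V_j\rho_j=\sum_iV_if_i^2 .
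\]
Next choose $r_0,c_0>0$ such that $W(x)\ge c_0$ for $|x|\le r_0$. If $Q\subset\R^d$ is
a cube of diameter $r_0\ep$, then $\rho_i\ge c_0\ep^{-d}\mu(Q)$ for every particle
in $Q$. Hence $\omega(Q)\le\ep^d/c_0$. Summing over a tiling of $\R^d$ by such cubes
gives $M_\ep*\omega\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vol}]
Expanding the square and applying \eqref{schur}, we find
\[
\|\psi\nu\|_W^2\le\int_\Om\psi^2\,d\omega-2\int_\Om\psi\,(W_\ep*\psi)\,d\omega
+\int_\Om\psi\,(W_\ep*\psi)\,dx .
\]
For $\psi=1$ the right side equals $\cD$, and the left side is nonnegative because
$\widehat W>0$. This is \eqref{vol1}. For general $\psi$, \eqref{smooth} and
$\omega(\Om)\le1$ give \eqref{vol2}. If $\|\psi\|_{C^2}\le1$, we apply \eqref{vol2} to
$\sqrt{2\pm\psi}$ and obtain $2\cD\pm\cD(\psi)\ge-C\ep^2$. This proves the first bound
in \eqref{vol3}. The second follows from the first and \eqref{vol2}.
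\end{proof}

We now introduce the nonnegative quantities
\[
\eta_i=\rho_i\,e(z_i|z),\qquad
\cH=\sum_i\tfrac12m_i|w_i|^2+\sum_iV_i\eta_i+\cD .
\]
Let $p_0=\frac12\min p>0$. Applying \eqref{vol2} to $\sqrt{p-p_0}$ gives
$\cD(p)\ge p_0\cD-C\ep^2$. Together with \eqref{vol3}, this shows that for a
sufficiently large constant $C_1$,
\begin{equation}\label{equiv}
c(\cH+\ep^2)\le\cF:=\cE+C_1\ep^2\le C(\cH+\ep^2).
\end{equation}

The time derivative of $\cE$ will involve the matrix kernel $K$ with the even entries
\[
K^{lm}(x)=-\partial_l\big(x_mW(x)\big),\qquad
\widehat{K^{lm}}(\xi)=\xi_l\,\partial_m\widehat W(\xi),\qquad 1\le l,m\le d .
\]
We estimate it by comparing its symbol with that of $W$. For $r>0$ let
\[
\Lambda(r)=r\max\{1,\log(1/r)\}\ \text{ in case (K1)},\qquad
\Lambda(r)=r\ \text{ in case (K2)}.
\]
The function $\Lambda$ is nondecreasing, $\Lambda(r)\ge r$, and
$\Lambda(Cr)\le C\Lambda(r)$ for $C\ge1$.

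\begin{lemma}[comparison of symbols]\label{lem:symbol}
For each entry $Y$ of $K$ and each $\psi\in C^2(\Om)$,
\[
\int_\Om|Y_\ep*\nu|^2\,d\omega\le C\cD,\qquad
|\langle\psi\nu,\nu\rangle_Y|\le C\|\psi\|_{C^2}\,\Lambda(\cD+\ep^2).
\]
\end{lemma}

\begin{proof}
In case (K2) let $Z=W$. In case (K1) let $Z(x)=2^dW(2x)$, so that
$\widehat Z(\xi)=\exp(-|\xi|^2/16)$ and
$|\widehat Y(\xi)|\le\frac12|\xi|^2\exp(-|\xi|^2/4)$. In both cases $0\le Z\le CM$ and
\[
|\widehat Y|^2\le C\,\widehat W\widehat Z\le C\widehat Z^2 .
\]
Put $f=Y_\ep*\nu$. From $2f_if_j\le f_i^2+f_j^2$ and $Z_\ep*\omega\le C$ we get
$\|f\omega\|_Z^2\le C\int_\Om f^2d\omega$. The Cauchy--Schwarz inequality in
\eqref{form} and the bound \eqref{vol1} then yield
\[
\int_\Om f^2d\omega=\langle f\omega,\nu\rangle_Y\le C\|f\omega\|_Z\|\nu\|_W
\le C\Big(\int_\Om f^2d\omega\Big)^{1/2}\cD^{1/2},
\]
which is the first assertion.

In case (K2), the second assertion follows from $|\widehat Y|\le C\widehat W$ and
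\eqref{vol3}. In case (K1), let $L\ge1$ and separate the frequencies $|\xi|^2\le8L$
from the frequencies $|\xi|^2>8L$. This gives
$|\widehat Y|\le C(L\widehat W+\exp(-L)\widehat Z)$. Since $Z_\ep*|\nu|\le C$ and
$|\nu|(\Om)\le2$, we have $\|\psi\nu\|_Z\le C\|\psi\|_\infty$. Consequently
\[
\begin{aligned}
|\langle\psi\nu,\nu\rangle_Y|
&\le CL\|\psi\nu\|_W\|\nu\|_W+C\exp(-L)\|\psi\nu\|_Z\|\nu\|_Z\\
&\le C\|\psi\|_{C^2}\big(L(\cD+\ep^2)+\exp(-L)\big).
\end{aligned}
\]
It remains to take $L=\max\{1,-\log(\cD+\ep^2)\}$.
\end{proof}

We have no uniform upper or lower bound on the $\rho_i$. The next lemma allows us to
do without one. Write
\[
a_i=P_i-P(t,x_i),\qquad b_i=\rho_i-\rho(t,x_i).
\]

\begin{lemma}\label{lem:thermo}
Fix $F_0\ge1$. For all $i,j$ and all $F\in[0,F_0]$,
\begin{gather}
|P(z_i|z)|+|s_i-s|^2\le Ce(z_i|z),\label{th1}\\
(|a_i|+|b_i|)F\le C(\eta_i+F^2),\label{th2}\\
|a_i|\,|b_j|\le C(\eta_i+\eta_j),\label{th3}
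\end{gather}
where the constant in \eqref{th2} also depends on $F_0$.
\end{lemma}

\begin{proof}
Let $\tau_-=\frac12\min\tau$ and $\tau_+=2\max\tau$, and call particle $i$
\emph{regular} if $\tau_i\in[\tau_-,\tau_+]$. On the compact convex set
$[\tau_-,\tau_+]\times S$ we have $e(z'|z)\ge c|z'-z|^2$ by (E1). For a regular particle
this gives \eqref{th1}, together with $|a_i|+|b_i|\le C$ and
$a_i^2+b_i^2\le C\eta_i$. Hence \eqref{th2} holds as well.

Suppose that $i$ is not regular. The segment from $z$ to $z_i$ leaves the compact set at
a point $z'$ with $|z'-z|\ge\tau_-$. By convexity,
\[
e(z_i|z)\ge\frac{|z_i-z|}{|z'-z|}\,e(z'|z)\ge c|z_i-z|\ge c(1+\tau_i).
\]
Since $e_i=e(z_i|z)+O(1+\tau_i)$, (E2) gives $1+\tau_i+e_i^++P_i\le Ce(z_i|z)$.
This proves \eqref{th1}. Multiplying by $\rho_i$, we obtain
\begin{equation}\label{irreg}
1+\rho_i+\rho_ie_i^++\rho_iP_i\le C\eta_i .
\end{equation}
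We also have $P_i\le C\eta_i$. Indeed, $P_i\le\tau_-\rho_iP_i$ if $\tau_i<\tau_-$,
while $P_i\le C$ if $\tau_i>\tau_+$, by (E2) and because $e$ decreases in $\tau$.
Thus $|a_i|+|b_i|\le C\eta_i$, which proves \eqref{th2}.

If $j$ is regular, \eqref{th3} follows from \eqref{th2} with $F=|b_j|$. If $i$ is
regular, we apply \eqref{th2} to particle $j$ with $F=|a_i|$. If neither is regular,
then $|a_ib_j|\le P_i\rho_j+C(\eta_i+\eta_j)$. For $\rho_j\le\rho_i$ we have
$P_i\rho_j\le C\eta_i$ by \eqref{irreg}. For $\rho_j>\rho_i$, (E2) gives
$P_i\le C(1+e^+(\tau_i,s_j))\le C(1+e_j^+)$, so that $P_i\rho_j\le C\eta_j$ by
\eqref{irreg}.
\end{proof}

Taking $F=1$ in \eqref{th2} and using $m_i=V_i(\rho+b_i)$, we obtain in particular
\begin{equation}\label{mass}
\sum_im_i+\sum_iV_i(|a_i|+|b_i|)\le C(1+\cH).
\end{equation}
We can now estimate the error in the work done by the pressure forces on the exact
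velocity field.

\begin{lemma}\label{lem:stress}
The quantity $\cR=\sum_im_i\,(g_i\cdot u-P_i\dv u)$ satisfies
$|\cR|\le C\Lambda(\cH+\ep^2)$.
\end{lemma}

\begin{proof}
Define
\[
k(x,y)=-(u(x)-u(y))\cdot\nabla W_\ep(x-y)-\dv u(x)\,W_\ep(x-y)
\]
and $B(\lambda,\lambda')=\iint k(x,y)\,d\lambda(x)\,d\lambda'(y)$. Here one variable
ranges over $\Om$ and the other over $\R^d$; by periodicity it does not matter which.
By \eqref{major}, $|k(x,y)|\le CM_\ep(x-y)$. We have
$m_im_jp_i/\rho_i^2=V_iP_im_j$ and $m_iP_i=V_iP_i\rho_i$. Hence \eqref{virtual} and the
definition of $\rho_i$ give $\cR=B(\sum_iV_iP_i\delta_{x_i},\mu)$. Substituting
\[
\sum_iV_iP_i\delta_{x_i}=P\,dx+P\nu+a\omega,\qquad \mu=\rho\,dx+\rho\nu+b\omega,
\]
we get $\cR=\mathrm{I}+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
\[
\begin{aligned}
\mathrm{I}&=B(P\,dx,\mu)+B(P\nu+a\omega,\rho\,dx),&
\mathrm{II}&=B(a\omega,b\omega),\\
\mathrm{III}&=B(a\omega,\rho\nu)+B(P\nu,b\omega),&
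\mathrm{IV}&=B(P\nu,\rho\nu).
\end{aligned}
\]

\emph{Term I.} Integration by parts gives
\[
\begin{aligned}
\int k(x,y)P(x)\,dx&=\int\big[\nabla P(x)\cdot(u(x)-u(y))\big]W_\ep(x-y)\,dx,\\
\int k(x,y)\rho(y)\,dy&=\int\big[\nabla\rho(y)\cdot(u(y)-u(x))
+\rho(y)(\dv u(y)-\dv u(x))\big]W_\ep(x-y)\,dy .
\end{aligned}
\]
Each bracket is a $C^2$ function of the integration variable and vanishes at $x=y$.
Both integrals are therefore $O(\ep^2)$ by \eqref{smooth}. By \eqref{mass},
$|\mathrm I|\le C\ep^2(1+\cH)$.

\emph{Term II.} By \eqref{th3} and Lemma~\ref{lem:comp},
\[
|\mathrm{II}|\le C\sum_i\sumj V_iV_j(\eta_i+\eta_j)M_\ep(x_{ij})
\le C\sum_iV_i\eta_i\le C\cH .
\]

\emph{Term III.} Write $\nabla u:K=\sum_{l,m}\partial_mu_l\,K^{lm}$.
Taylor's formula and \eqref{major} give
\[
\begin{aligned}
k(x,y)\rho(y)&=\rho(x)\nabla u(x):K_\ep(x-y)+O\big(\ep M_\ep(x-y)\big),\\
k(x,y)P(x)&=P(y)\nabla u(y):K_\ep(x-y)+O\big(\ep M_\ep(x-y)\big).
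\end{aligned}
\]
Since $M_\ep*|\nu|\le C$, the numbers $F_i=|(K_\ep*\nu)(x_i)|+\ep$ are bounded by a
constant, and $|\mathrm{III}|\le C\sum_iV_i(|a_i|+|b_i|)F_i$. By \eqref{th2} and
Lemma~\ref{lem:symbol},
\[
|\mathrm{III}|\le C\sum_iV_i(\eta_i+F_i^2)\le C(\cH+\ep^2).
\]

\emph{Term IV.} Here $P(x)\rho(y)k(x,y)$ is integrated against $d\nu(x)\,d\nu(y)$, so
it may be replaced by its symmetric part. Let $\bar x=(x+y)/2$. For $f_1,f_2\in C^2$,
\[
\tfrac12\big(f_1(x)f_2(y)+f_1(y)f_2(x)\big)=(f_1f_2)(\bar x)+O(|x-y|^2),
\]
and $u(x)-u(y)=((x-y)\cdot\nabla)u(\bar x)+O(|x-y|^3)$. The first term of $k$ is
symmetric. We use these expansions with $(f_1,f_2)=(P,\rho)$ and $(P\dv u,\rho)$, and
recall that $P\rho=p$. With $A=p\nabla u\in C^2$, the symmetric part equals
$A(\bar x):K_\ep(x-y)+O(\ep^2M_\ep(x-y))$. Up to an error of the same order,
$A(\bar x)$ can be replaced by $\frac12(A(x)+A(y))$. Since $K$ is even,
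\[
\mathrm{IV}=\sum_{l,m}\big\langle(p\,\partial_mu_l)\nu,\nu\big\rangle_{K^{lm}}+O(\ep^2).
\]
Lemma~\ref{lem:symbol} gives $|\mathrm{IV}|\le C\Lambda(\cD+\ep^2)$. Adding the four
bounds proves the lemma.
\end{proof}

These estimates lead to the main result of this subsection.

\begin{theorem}[numerical stability]\label{thm:stab}
There is a constant $\kappa\in(0,1]$ such that every solution of \eqref{sph} with
entropies in $S$ satisfies
\[
\sup_{0\le t\le T}\cF(t)\le C\big(\cF(0)+\cF(0)^\kappa\big).
\]
One can take $\kappa=\exp(-CT)$ in case {\rm(K1)} and $\kappa=1$ in case {\rm(K2)}.
\end{theorem}

\begin{proof}
We differentiate the second line of \eqref{relE}. Along the path of particle $i$, a
field $f$ has the derivative $\dot f=D_tf+w_i\cdot\nabla f$. Since
$de=-p\,d\tau+\theta\,ds$ and $D_tu=-\tau\nabla p$,
\[
\begin{aligned}
\frac d{dt}\big(e+p\tau+\theta(s_i-s)\big)&=\tau\dot p+(s_i-s)\dot\theta,\\
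\frac d{dt}\tfrac12|w_i|^2&=w_i\cdot\big(g_i+\tau\nabla p-(w_i\cdot\nabla)u\big).
\end{aligned}
\]
By \eqref{energy}, $\sum_im_i(w_i\cdot g_i+\dot e_i)=-\cR-\sum_im_iP_i\dv u$.
The terms $\tau w_i\cdot\nabla p$ cancel, and we are left with
\[
\begin{aligned}
\dot\cE={}&-\cR-\sum_im_i\big[w_i\cdot(w_i\cdot\nabla)u+(s_i-s)\,w_i\cdot\nabla\theta\big]\\
&-\sum_im_i\big[P_i\dv u+\tau D_tp+(s_i-s)D_t\theta\big]+\int_\Om\partial_tp\,dx .
\end{aligned}
\]
Let $P_\tau$ and $P_s$ be the partial derivatives of $P(\tau,s)$. The equations
\eqref{euler} imply
\[
\tau D_tp=(\tau P_\tau-P)\dv u,\qquad D_t\theta=-P_s\dv u,\qquad
\int_\Om\partial_tp\,dx=\int_\Om P_\tau\dv u\,dx .
\]
The second bracket therefore equals $(P(z_i|z)+\tau_iP_\tau)\dv u$, and
\begin{equation}\label{ident}
\dot\cE=-\cR+\cD(P_\tau\dv u)-\sum_im_i\big[w_i\cdot(w_i\cdot\nabla)u
+(s_i-s)\,w_i\cdot\nabla\theta+P(z_i|z)\dv u\big].
\end{equation}
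We bound the three terms by Lemma~\ref{lem:stress}, \eqref{vol3} and \eqref{th1},
respectively. In view of \eqref{equiv}, the result is
\begin{equation}\label{ode}
\dot\cF\le C_2\Lambda(\cF).
\end{equation}
In case (K2), Gronwall's inequality finishes the proof. In case (K1), the function
$y=\log\cF$ satisfies $\dot y\le C_2(1+\max\{-y,0\})$. The right side is Lipschitz
in $y$, and
\[
C_2t+\max\{y(0),\,y(0)\exp(-C_2t)\}
\]
is a supersolution with the same initial value. Hence
$\cF(t)\le\exp(C_2T)\max\{\cF(0),\cF(0)^\kappa\}$ with $\kappa=\exp(-C_2T)$.
\end{proof}

\subsection{Convergence of the numerical scheme}\label{sec:conv}

Consistency and stability now give the error estimate.

\begin{theorem}[convergence]\label{thm:conv}
Let $W$ satisfy {\rm(K1)} or {\rm(K2)}, let $e$ satisfy {\rm(E1)} and {\rm(E2)}, and let
$(\rho,u,s)\in C^3([0,T]\times\Om)$ solve \eqref{euler} with $\rho>0$. For the initial
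data {\rm(I1)} or {\rm(I2)}, the solution of \eqref{sph} satisfies
\[
\sup_{0\le t\le T}\Err(t)\le C(\ep^2+\sigma)^{\kappa/2},
\]
where $\kappa$ is as in Theorem~\ref{thm:stab}. For {\rm(I3)} the same bound holds for
the expectation of the left side. In particular, the scheme converges under
\eqref{limit} for the data {\rm(I2)}, for {\rm(I3)}, and for {\rm(I1)} with
$h=O(N^{-1/d})$.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{errF}
\Err\le C(\cF^{1/2}+\cF).
\end{equation}
For the velocity term this follows from \eqref{equiv}. By the Cauchy--Schwarz inequality
and \eqref{mass}, the same bound holds for $\sum_im_i|w_i|$. It holds for
$\sum_iV_i|b_i|$ by \eqref{th2} with $F=\min\{1,\cF^{1/2}\}$. For the two fields we write
\[
\rho_N=W_\ep*(\rho\,dx+\rho\nu+b\omega),\qquad
J_N=W_\ep*(\rho u\,dx+\rho u\nu+bu\omega+w\mu).
\]
The first term in each expression is handled by \eqref{smooth}. For the second,
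$\widehat W^2\le\widehat W$ and \eqref{vol3} give
$\|W_\ep*(\psi\nu)\|_{L^2}\le\|\psi\nu\|_W\le C\cF^{1/2}$ when $\psi$ is $\rho$ or a
component of $\rho u$. The remaining terms have $L^1$ norm at most
$C\sum_i(V_i|b_i|+m_i|w_i|)$. This proves \eqref{errF}.

Theorem~\ref{thm:stab} now gives $\sup_t\Err(t)\le C(\cF(0)^{\kappa/2}+\cF(0))$.
The error bound follows from Theorem~\ref{thm:cons}, together with Jensen's inequality
in case (I3).

Finally, \eqref{limit} implies $\sigma\to0$ in each of the stated cases. For (I2) this
holds because $h=N^{-1/d}$ and $1+\sigma$ is a Riemann sum for $\int W$ with
step $h/\ep$.
\end{proof}

If $N\ep^d$ is held fixed, the estimate contains a term that does not vanish as
$\ep\to0$. Appendix~\ref{app} shows that such a term is present in the actual error.

\section{Examples}\label{sec:examples}

We verify the hypotheses for some specific gases and kernels and record the resulting
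rates.

\medskip\noindent\textbf{Example 1.}
An ideal gas with adiabatic exponent $\gamma>1$ has
$e=\tau^{1-\gamma}\exp(s)/(\gamma-1)$. Then $P=(\gamma-1)e$, $\partial_s^2e=e$, and the
Hessian of $e$ has determinant $(\gamma-1)e^2/\tau^2$. So (E1) and (E2) hold.
Barotropic flows are included by taking $e=e_0(\tau)+s^2/2$ and $s=s_i=0$. The choices
$e_0=\tau^{1-\gamma}/(\gamma-1)$ and $e_0=-\log\tau$ cover the laws $p=\rho^\gamma$ for
all $\gamma\ge1$.

\medskip\noindent\textbf{Example 2.}
For the Gaussian kernel and the grid data (I2), we have
$\sigma\le C\exp(-\pi^2\ep^2/h^2)$. Hence
\[
\sup_t\Err(t)\le C\big(\ep^2+\exp(-\pi^2\ep^2/h^2)\big)^{\kappa/2}.
\]
As for the fixed grids of \cite{MS,TWZ}, the saturation term is exponentially small
in $(\ep/h)^2$, although the flow distorts the grid.

\medskip\noindent\textbf{Example 3.}
Let $\varphi=\varphi_{d+2,\ell}$, $\ell\ge1$, be the Wendland function of smoothness
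$C^{2\ell}$ for dimension $d+2$. It is nonnegative and compactly supported. Let
$\Phi_n(r)$ be the Fourier transform of $\varphi(|\cdot|)$ in $\R^n$ at $|\xi|=r$.
By \cite[Theorem 10.35]{Wendland}, $\Phi_{d+2}(r)$ lies between two positive multiples
of $(1+r)^{-d-2\ell-3}$. Differentiating the Bessel function formula for radial Fourier
transforms gives $\Phi_d'(r)=-r\Phi_{d+2}(r)/(2\pi)$. Integrating from $r$ to infinity,
we find
\[
\Phi_d(r)\ge c(1+r)^{-d-2\ell-1},\qquad r|\Phi_d'(r)|\le C(1+r)^{-d-2\ell-1},
\]
and also $\Phi_d(r)\le C(1+r)^{-d-2\ell-1}$. Thus $\varphi(|x|)$, normalized in $\R^d$,
satisfies (K2). For $d=2,3$ the simplest such kernel is a multiple of
$(1-|x|)_+^5(5|x|+1)$. The error is $O(\ep+h/\ep)$ for the scattered data (I1) and
$O(\ep+(h/\ep)^{\ell+(d+1)/2})$ for the grid data (I2).

\section{Artificial viscosity}\label{sec:visc}

Barotropic SPH codes commonly add a dissipative force between approaching particles
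\cite{Monaghan}. Assume that $W$ is also radial and nonincreasing in $|x|$. With
$v_{ij}=v_i-v_j$, replace the velocity equation in \eqref{sph} by
\[
\dot v_i=g_i+f_i,\qquad
f_i=\sumj\frac{2\alpha\ep\,m_j}{\rho_i+\rho_j}\,
\frac{\chi_{ij}}{|x_{ij}|^2+0.01\ep^2}\,\nabla W_\ep(x_{ij}),\qquad
\chi_{ij}=\min\{v_{ij}\cdot x_{ij},0\}.
\]
The new force is locally Lipschitz and grows at most linearly in the velocities, so
solutions remain global.

\begin{theorem}
If $0\le\alpha\ep\le1$, the error bound of Theorem~\ref{thm:conv} holds for the
modified scheme with $\ep^2+\sigma$ replaced by $\ep^2+\alpha\ep+\sigma$.
\end{theorem}

\begin{proof}
The only change in \eqref{ident} is the additional term $\sum_im_iw_i\cdot f_i$. Put
$u_{ij}=u(x_i)-u(x_j)$. Pairs with $x_{ij}=0$ do not contribute. Exchanging $i$ and $j$
and using $\nabla W_\ep(x)=-|\nabla W_\ep(x)|\,x/|x|$, we get
\[
\sum_im_iw_i\cdot f_i=\sum_i\sumj
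\frac{\alpha\ep\,m_im_j\,|\nabla W_\ep(x_{ij})|}
{(\rho_i+\rho_j)\,|x_{ij}|\,(|x_{ij}|^2+0.01\ep^2)}
\big(\chi_{ij}\,u_{ij}\cdot x_{ij}-\chi_{ij}^2\big).
\]
The last factor is at most $\frac14(u_{ij}\cdot x_{ij})^2\le C|x_{ij}|^4$, and
$m_j/(\rho_i+\rho_j)\le V_j$. By \eqref{major}, Lemma~\ref{lem:comp} and \eqref{mass},
the sum is at most
\[
C\alpha\ep\sum_im_i(M_\ep*\omega)(x_i)\le C\alpha\ep(1+\cH).
\]
Hence $\cF+\alpha\ep$ satisfies \eqref{ode}, with a larger constant. The proofs of
Theorems~\ref{thm:stab} and~\ref{thm:conv} then apply to this function.
\end{proof}

\section{Conclusion}\label{sec:concl}

For the kernels and equations of state considered here, classical SPH converges to a
smooth periodic Euler flow as $\ep\to0$ if the particles are placed in any of the
standard ways and the number of neighbors tends to infinity. By
Theorem~\ref{thm:sat}, no placement converges otherwise. Stability holds for all
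particle configurations, because disorder reduces the total particle volume and this
costs energy when the pressure is positive.

The analysis has limits. We do not claim that the rates are optimal: the formal order
in $\ep$ is two, and our exponent for the Gaussian deteriorates with $T$. The theorem
does not treat B-spline kernels or the Wendland kernel $(1-|x|)_+^4(4|x|+1)$ in two and
three dimensions. For the latter, Proposition~\ref{prop:vol} remains valid, and what is
missing is a substitute for Lemma~\ref{lem:symbol}. Variable smoothing lengths, free
surfaces and shocks also lie outside the present argument.

\appendix
\section{Saturation errors}\label{app}

The volume inequality also bounds the error from below. The dimension count in the
proof is a standard device; a matrix version is used for Gaussian mixtures
in \cite{WBD}.

\begin{theorem}[saturation]\label{thm:sat}
Let $\beta=\min\{\widehat W(\xi):|\xi|_\infty\le2\pi(2N\ep^d)^{1/d}\}$. For arbitrary
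masses, positions and velocities of $N$ particles, and for every $t\in[0,T]$,
\[
\tfrac12\beta\le\cD\le C\big(\Err(t)+\ep^2\big).
\]
Consequently, if $\ep\to0$ and $\Err(t)\to0$ at even one time $t$, then
$N\ep^d\to\infty$.
\end{theorem}

\begin{proof}
Let $n=\lfloor(2N)^{1/d}\rfloor$. The trigonometric polynomials with frequencies in
$\{0,\dots,n\}^d$ form a space of dimension $R=(n+1)^d>2N$. Those vanishing at all
particles form a subspace of dimension at least $R/2$. Let $\{\zeta_l\}$ be an
orthonormal basis of this subspace in $L^2(\Om)$, and put $f=R^{-1}\sum_l|\zeta_l|^2$.
For an orthonormal basis of the whole space the sum of squared moduli equals $R$.
Therefore $0\le f\le1$. Moreover $I:=\int_\Om f\,dx\ge\frac12$, $f(x_i)=0$ for all $i$,
and the frequencies of $f$ lie in $\{-n,\dots,n\}^d$. By the Cauchy--Schwarz inequality
and \eqref{vol1},
\[
I=-\int_\Om f\,d\nu\le\beta^{-1/2}\|f\|_{L^2}\|\nu\|_W\le\beta^{-1/2}I^{1/2}\cD^{1/2}.
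\]
Hence $\cD\ge\beta I\ge\beta/2$.

For the upper bound, use $V_i=m_i\tau-V_i\tau b_i$ to write
\[
\cD=\int_\Om\tau(\rho-\rho_N)\,dx+\int_\Om(W_\ep*\tau-\tau)\,d\mu+\sum_iV_i\tau b_i .
\]
The first and last terms are at most $C\Err(t)$. The middle term is at most
$C\ep^2\mu(\Om)$ by \eqref{smooth}, and $\mu(\Om)=\int_\Om\rho_N\,dx\le C+\Err(t)$.

Finally, $\widehat W$ is continuous and positive, so $\beta$ stays bounded away from
zero along any subsequence on which $N\ep^d$ is bounded.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BMV} B. Ben Moussa and J.-P. Vila, Convergence of SPH method for scalar
nonlinear conservation laws, \emph{SIAM J. Numer. Anal.} 37 (2000).
\bibitem{Dafermos} C. M. Dafermos, The second law of thermodynamics and stability,
\emph{Arch. Rational Mech. Anal.} 70 (1979).
\bibitem{DA} W. Dehnen and H. Aly, Improving convergence in smoothed particle
hydrodynamics simulations without pairing instability, \emph{Mon. Not. R. Astron. Soc.}
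425 (2012).
\bibitem{DGP} R. Di Lisio, E. Grenier and M. Pulvirenti, The convergence of the SPH
method, \emph{Comput. Math. Appl.} 35 (1998).
\bibitem{DiPerna} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation
laws, \emph{Indiana Univ. Math. J.} 28 (1979).
\bibitem{Evers} J. H. M. Evers, I. A. Zisis, B. J. van der Linden and M. H. Duong, From
continuum mechanics to SPH particle systems and back: systematic derivation and
convergence, \emph{Z. Angew. Math. Mech.} 98 (2018).
\bibitem{FW1} T. Franz and H. Wendland, Convergence of the smoothed particle
hydrodynamics method for a specific barotropic fluid flow: constructive kernel theory,
\emph{SIAM J. Math. Anal.} 50 (2018).
\bibitem{FW2} T. Franz and H. Wendland, An improved convergence result for the smoothed
particle hydrodynamics method, \emph{SIAM J. Math. Anal.} 53 (2021).
\bibitem{GMN} T. O. Gallou\"et, Q. M\'erigot and A. Natale, Convergence of a Lagrangian
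discretization for barotropic fluids and porous media flow, \emph{SIAM J. Math. Anal.}
54 (2022).
\bibitem{GM} R. A. Gingold and J. J. Monaghan, Smoothed particle hydrodynamics: theory
and application to non-spherical stars, \emph{Mon. Not. R. Astron. Soc.} 181 (1977).
\bibitem{Lucy} L. B. Lucy, A numerical approach to the testing of the fission
hypothesis, \emph{Astron. J.} 82 (1977).
\bibitem{MS} V. Maz'ya and G. Schmidt, \emph{Approximate Approximations}, American
Mathematical Society, 2007.
\bibitem{Monaghan} J. J. Monaghan, Smoothed particle hydrodynamics, \emph{Rep. Prog.
Phys.} 68 (2005).
\bibitem{Oel} K. Oelschl\"ager, On the connection between Hamiltonian many-particle
systems and the hydrodynamical equations, \emph{Arch. Rational Mech. Anal.} 115 (1991).
\bibitem{Quinlan} N. J. Quinlan, M. Basa and M. Lastiwka, Truncation error in mesh-free
particle methods, \emph{Int. J. Numer. Methods Eng.} 66 (2006).
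\bibitem{Rasio} F. A. Rasio, Particle methods in astrophysical fluid dynamics,
\emph{Prog. Theor. Phys. Suppl.} 138 (2000).
\bibitem{Rosenthal} H. P. Rosenthal, On the subspaces of $L^p$ ($p>2$) spanned by
sequences of independent random variables, \emph{Israel J. Math.} 8 (1970).
\bibitem{Serfaty} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix
by M. Duerinckx and S. Serfaty, \emph{Duke Math. J.} 169 (2020).
\bibitem{Swegle} J. W. Swegle, D. L. Hicks and S. W. Attaway, Smoothed particle
hydrodynamics stability analysis, \emph{J. Comput. Phys.} 116 (1995).
\bibitem{TWZ} X. Tian, Y. Wu and Y. Zhang, Gaussian radial basis functions collocation
for fractional PDEs: methodology and error analysis, arXiv:2312.17461, 2023.
\bibitem{Vacondio} R. Vacondio et al., Grand challenges for smoothed particle
hydrodynamics numerical schemes, \emph{Comput. Part. Mech.} 8 (2021).
\bibitem{WBD} H. Wang, L. Barletta and A. Dytso, An improved lower bound on cardinality
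of support of the amplitude-constrained AWGN channel, arXiv:2512.22691, 2025.
\bibitem{Wendland} H. Wendland, \emph{Scattered Data Approximation}, Cambridge
University Press, 2005.
\bibitem{Willerton} S. Willerton, Spread: a measure of the size of metric spaces,
\emph{Int. J. Comput. Geom. Appl.} 25 (2015).
\bibitem{Yud} V. I. Yudovich, Non-stationary flow of an ideal incompressible liquid,
\emph{USSR Comput. Math. Math. Phys.} 3 (1963).
\bibitem{Zhu} Q. Zhu, L. Hernquist and Y. Li, Numerical convergence in smoothed particle
hydrodynamics, \emph{Astrophys. J.} 800 (2015).
\end{thebibliography}

\end{document}
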